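\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{esint}
\usepackage[colorlinks=true]{hyperref}
\usepackage[capitalize]{cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\pb}{\mathcal{P}}
\newcommand{\aleq}{\lesssim}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Regularity threshold for the rigidity of the Poisson bracket]{The regularity threshold for the $C^0$-rigidity of the Poisson bracket in dimension four}
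\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the $C^0$-rigidity of the Poisson bracket fails for Lipschitz functions in every dimension $2n\ge4$. On $\R^4$, every pair of compactly supported continuous functions is a uniform limit of compactly supported Lipschitz pairs with
\begin{equation*}
 \{H_k,G_k\}=0\quad\text{almost everywhere.}
\end{equation*}
Their gradients can be taken in $W^{s,q}$ if and only if $sq<2$. The approximation uses Lagrangian fibrations with conical singularities. Rigidity for $sq\ge 2$ follows from a commutator estimate for the bracket.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Poisson brackets of smooth functions}
On a symplectic manifold $(M^{2n},\omega)$ the Poisson bracket is the Jacobian-type expression defined by
\begin{equation}\label{eq:bracket}
 \{H,G\}\,\omega^n=n\,dH\wedge dG\wedge\omega^{n-1}.
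\end{equation}
It involves derivatives, and yet it cannot be made small by a uniformly small perturbation. Cardin and Viterbo \cite{CV08} discovered that compactly supported $C^{1,1}$ functions $H,G$ commute if they are uniform limits of compactly supported functions $H_k,G_k$ whose brackets tend uniformly to zero. Entov and Polterovich \cite{EP10} and Buhovsky \cite{B10} proved, for compactly supported smooth functions, that
\begin{equation}\label{eq:rigidity}
 \norm{\{H,G\}}_{L^\infty}\le\liminf_{k\to\infty}\norm{\{H_k,G_k\}}_{L^\infty}
 \quad\text{if $(H_k,G_k)\to(H,G)$ uniformly.}
\end{equation}
This \emph{$C^0$-rigidity} is the counterpart for functions of the Eliashberg--Gromov theorem, and it has led to the Poisson bracket invariants of \cite{BEP12}.

When $n=1$ the bracket is the Jacobian of the map $(H,G)$, and \eqref{eq:rigidity}, first proved in \cite{Z07}, follows from the Brouwer degree and the area formula. When $n\ge2$ the known proofs use hard symplectic topology, such as the energy--capacity inequality \cite{H90}.

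\subsection*{Poisson brackets of Lipschitz functions}
Both sides of \eqref{eq:rigidity} make sense for Lipschitz functions, and for $n=1$ the degree argument applies to them without change. To our knowledge it was not known, for any $n\ge2$, whether \eqref{eq:rigidity} holds in this class, or even whether Lipschitz pairs that commute almost everywhere can converge to a smooth pair that does not commute. Davini and Zavidovique \cite[Section~5]{DZ13} asked the related question whether such an almost everywhere condition forces the Lax--Oleinik semigroups of convex Hamiltonians to commute. A weak notion of commutation for nonsmooth Hamiltonians is studied in \cite{VC11}, and flexibility for smooth functions, with integral norms in place of the uniform norm, in \cite{S15}.

Our main result is that in dimension four no rigidity is left.

\begin{theorem}\label{th:dense}
For every $H,G\in C_c(\R^4)$ there are compactly supported Lipschitz functions $H_k,G_k$, converging uniformly to $H,G$, such that
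\begin{equation*}
 \{H_k,G_k\}=0\quad\text{almost everywhere in $\R^4$.}
\end{equation*}
Moreover $DH_k,DG_k\in W^{s,q}(\R^4)$ for all $s\in(0,1]$ and $q\ge1$ with $sq<2$.
\end{theorem}

On a general four-manifold there is exactly one obstruction, and it is homological. We regard a pair of functions as a map $F=H+iG$ into $\C$ and write $\pb(F):=\{H,G\}$.

\begin{theorem}\label{th:closure}
Let $(M,\omega)$ be a symplectic four-manifold and $F\in C_c^\infty(M,\C)$. The following are equivalent.
\begin{enumerate}
\item $F$ is a uniform limit of locally Lipschitz maps $F_k$ with $\pb(F_k)=0$ almost everywhere.
\item For every regular value $y\neq0$ of $F$ and every component $\Sigma$ of $F^{-1}(y)$ one has $\int_\Sigma\omega=0$.
\end{enumerate}
In that case one can take $\supp F_k\subset\supp F$ and $F_k\in W^{2,q}$ for every $q\in[1,2)$.
\end{theorem}

\begin{proof}[Proof of \cref{th:dense}, assuming \cref{th:closure}]
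We may assume that $H$ and $G$ are smooth. Condition (2) holds because $\omega$ is exact, and this settles the case $s=1$. If $s<1$ and $sq<2$, choose $s'\in(s,1)$ and $q'\ge q$ with $1<s'q'<2$. The Gagliardo--Nirenberg inequality \cite{BM18} gives $DF_k\in W^{1,s'q'}\cap L^\infty\subset W^{s',q'}$. As $DF_k$ has compact support, it belongs to $W^{s,q}$.
\end{proof}

The restriction $sq<2$ in \cref{th:dense} is optimal, by the case $n=2$ of the next statement.

\begin{theorem}\label{th:rigid}
Let $n\ge2$, $s\in(0,1]$, $q\in[1,\infty)$ and $sq\ge2n-2$. Let $H_k,G_k$ be compactly supported Lipschitz functions on $\R^{2n}$ with $DH_k\in W^{s,q}(\R^{2n})$, converging uniformly to $H,G$. Then, at every point $x$ where $H$ and $G$ are differentiable,
\begin{equation*}
 |\{H,G\}(x)|\le\liminf_{k\to\infty}\norm{\{H_k,G_k\}}_{L^\infty}.
\end{equation*}
\end{theorem}

No bound on the Lipschitz or Sobolev norms of the sequence is assumed. We prove \cref{th:rigid} in \cref{s:rigid}. A commutator estimate shows that mollification almost preserves the bracket outside a set whose image in $\C$ has small area, and a change of variables in $\C$ then removes the error.

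The proof of \cref{th:closure} occupies \cref{s:fibrations,s:approx}. We replace finitely many fibres of $F$ by singular Lagrangian surfaces, foliate their neighbourhoods by Lagrangian surfaces, and collapse the remaining values onto a grid. The singularities are built from the area-preserving double cover $z\mapsto z^2/(\sqrt2|z|)$. Its graph is one of the cones of Schoen and Wolfson \cite{SW01}, and the use of branched covers to produce commutation that is only apparent goes back to Nelson \cite{N59}.

Rigidity fails for $sq<2$ in all dimensions $2n\ge4$, see \cref{co:alldim}. For $n\ge3$ our results are not complete: we do not decide the range $2\le sq<2n-2$, and we do not describe the closure of the set of commuting pairs. Our functions are not convex, so the question of \cite{DZ13} is not addressed either.

We record two further consequences.

\begin{remark}
Let $X_0,X_1,Y_0,Y_1\subset\R^4$ be compact, with $X_0\cap X_1=Y_0\cap Y_1=\emptyset$. Composing the functions of \cref{th:dense} with suitable cut-off functions, one obtains compactly supported Lipschitz functions with $H=j$ on $X_j$, $G=j$ on $Y_j$ and $\{H,G\}=0$ almost everywhere. Hence the invariant $pb_4$ of \cite{BEP12} vanishes identically on $\R^4$ once Lipschitz competitors are admitted.
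\end{remark}

\begin{remark}
On a closed symplectic manifold, a smooth map with commuting components has a fibre that no Hamiltonian diffeomorphism displaces \cite{EP06}. This is false for Lipschitz maps, already on $\CP^2$, see \cref{co:displace}.
\end{remark}

\section{Commutator estimates and rigidity}\label{s:rigid}

Both directions rely on the following consequence of \eqref{eq:bracket}. If $F$ is Lipschitz and $\Phi:\C\to\C$ is smooth, then almost everywhere
\begin{equation}\label{eq:chain}
 \pb(\Phi\circ F)=\bigl((\det D\Phi)\circ F\bigr)\,\pb(F).
\end{equation}
The main step towards \cref{th:rigid} is a smoothing result.

\begin{proposition}\label{pr:smoothing}
Let $n,s,q$ be as in \cref{th:rigid}. Let $F=H+iG$ be Lipschitz and compactly supported on $\R^{2n}$, with $DH\in W^{s,q}$. For every $\delta>0$ there is $F'\in C_c^\infty(\R^{2n},\C)$ with
\begin{equation*}
 \norm{F'-F}_{L^\infty}\le\delta
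 \qquad\text{and}\qquad
 \norm{\pb(F')}_{L^\infty}\le\norm{\pb(F)}_{L^\infty}+\delta.
\end{equation*}
\end{proposition}

The change of variables is provided by Moser's method \cite{M65}.

\begin{lemma}\label{la:moser}
Let $\eta\in(0,1)$ and let $K\subset\C$ be compact with area $|K|<\eta^4$. There is a diffeomorphism $\Phi$ of $\C$ with $|\Phi(y)-y|\le\eta$ and $0<\det D\Phi\le1$ everywhere, and $\det D\Phi=\eta$ on $K$.
\end{lemma}

\begin{proof}
Choose $\chi\in C_c^\infty(\C,[0,1-\eta])$ with $\chi=1-\eta$ on $K$ and $|\supp\chi|\le\eta^4$. The vector field $Y:=\chi*\frac{y}{2\pi|y|^2}$ satisfies $\operatorname{div}Y=\chi$ and $|Y|\le(|\supp\chi|/\pi)^{1/2}\le\eta^2$. Let $\Psi_t$, $t\in[0,1]$, be the flow of $Y/(1-t\chi)$. Its speed is at most $\eta$, and
\begin{equation*}
 \frac{d}{dt}\Psi_t^*\bigl((1-t\chi)\,dy_1\wedge dy_2\bigr)
 =\Psi_t^*\bigl((\operatorname{div}Y-\chi)\,dy_1\wedge dy_2\bigr)=0.
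\end{equation*}
Thus $\Phi:=\Psi_1^{-1}$ has Jacobian $1-\chi$.
\end{proof}

\begin{proof}[Proof of \cref{pr:smoothing}]
If $s=1$, then $q\ge2$ and $W^{1,q}\cap L^\infty\subset W^{1/2,2q}$ by \cite{BM18}. So we may assume $s<1$. Let $\Lambda$ be the Lipschitz constant of $F$, and let $F_\varepsilon:=\rho_\varepsilon*F$ with a standard mollifier supported in $B_\varepsilon$. Write $\{H,G\}=\Pi(DH,DG)$, where $\Pi$ is a constant bilinear form. As in \cite{CET94}, the commutator of the bracket with the mollification is
\begin{multline*}
 \pb(F_\varepsilon)(x)-\bigl(\rho_\varepsilon*\pb(F)\bigr)(x)\\
 =\iint\rho_\varepsilon(x-y)\rho_\varepsilon(x-z)\,\Pi\bigl(DH(z)-DH(y),DG(y)\bigr)\,dy\,dz.
\end{multline*}
Consequently
\begin{equation}\label{eq:commutator}
 |\pb(F_\varepsilon)(x)|\le\norm{\pb(F)}_{L^\infty}+C\Lambda\,\Theta_\varepsilon(x),
\end{equation}
where
\begin{equation*}
 \Theta_\varepsilon(x):=\fint_{B_\varepsilon(x)}\fint_{B_\varepsilon(x)}|DH(y)-DH(z)|\,dy\,dz.
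\end{equation*}

Fix $\eta\in(0,1)$ and consider the compact set $E_\varepsilon:=\{\Theta_\varepsilon\ge\eta\}$. Take a maximal family of disjoint balls $B_\varepsilon(x_1),\dots,B_\varepsilon(x_N)$ centred in $E_\varepsilon$. The doubled balls cover $E_\varepsilon$. By Jensen's inequality on each ball,
\begin{equation*}
 N\eta^q\aleq\varepsilon^{sq-2n}\iint_{|y-z|\le2\varepsilon}\frac{|DH(y)-DH(z)|^q}{|y-z|^{2n+sq}}\,dy\,dz.
\end{equation*}
The integral tends to zero with $\varepsilon$, and $sq-2n\ge-2$. Hence
\begin{equation*}
 |F_\varepsilon(E_\varepsilon)|\le4\pi\Lambda^2N\varepsilon^2\xrightarrow{\varepsilon\to0}0.
\end{equation*}
For small $\varepsilon$ we apply \cref{la:moser} to $K=F_\varepsilon(E_\varepsilon)$ and set $F':=\Phi\circ F_\varepsilon-\Phi(0)$. This map has compact support and $|F'-F|\le2\eta+\Lambda\varepsilon$. By \eqref{eq:chain} we have $|\pb(F')|\le\eta\Lambda^2$ on $E_\varepsilon$. Elsewhere, \eqref{eq:chain} and \eqref{eq:commutator} give $|\pb(F')|\le\norm{\pb(F)}_{L^\infty}+C\Lambda\eta$. It remains to take $\eta$ and then $\varepsilon$ small.
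\end{proof}

For smooth limits, \cref{th:rigid} now follows from \eqref{eq:rigidity}. For general limits we run the displacement argument of \cite{B10} at a point of differentiability. We use Hofer's inequality \cite{H90}: if the time-$T$ map of a compactly supported smooth Hamiltonian $K_t$ on $\R^{2n}$ displaces an open ball of radius $\varrho$, then $\int_0^T(\max K_t-\min K_t)\,dt\ge\pi\varrho^2$.

\begin{proof}[Proof of \cref{th:rigid}]
Let $x=0$, and let $h,g$ be the affine functions tangent to $H,G$ at $0$. Suppose that the conclusion fails. By \cref{pr:smoothing}, after passing to a subsequence, we may assume that $H_k,G_k$ are smooth and
\begin{equation*}
 \norm{\{H_k,G_k\}}_{L^\infty}\le a<b:=|\{h,g\}|.
\end{equation*}
Put $\tau:=1/(2|Dh|)$. Fix $\kappa\in(0,\frac12)$ with $4\kappa|Dg|<(b-a)\tau$, and let $0<4\delta<(b-a)\tau$. Choose $r$, and then $k$, so that $|H_k-h|+|G_k-g|\le\delta r$ on $B_{2r}$.

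Let $\tilde H:=H_k+\chi(h-H_k)$, where $\chi\in C_c^\infty(B_{2r},[0,1])$ equals $1$ on $B_r$. Denote by $\phi^t$ and $\tilde\phi^t$ the flows of $H_k$ and $\tilde H$, and set $T:=\tau r$ and $\psi:=\phi^{-T}\circ\tilde\phi^T$. On $B_{\kappa r}$ the map $\tilde\phi^T$ is a translation into $B_r$ that changes $g$ by $\pm bT$. The map $\phi^{-T}$ changes $G_k$ by at most $aT$. So on $B_{\kappa r}$,
\begin{equation*}
 |G_k\circ\psi-g(0)|\ge(b-a)T-(\kappa|Dg|+\delta)r>(\kappa|Dg|+\delta)r\ge\sup_{B_{\kappa r}}|G_k-g(0)|.
\end{equation*}
Thus $\psi$ displaces $B_{\kappa r}$. It is generated by $(\tilde H-H_k)\circ\phi^t$, so Hofer's inequality gives $2\delta\tau r^2\ge\pi\kappa^2r^2$. This is false for small $\delta$.
\end{proof}

\section{Lagrangian fibrations with conical singularities}\label{s:fibrations}

In dimension four, \eqref{eq:bracket} shows that a smooth submersion $f$ satisfies $\pb(f)=0$ exactly when its level sets are Lagrangian. The aim of this section is to achieve this near one level.

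\begin{proposition}\label{pr:onefibre}
Let $\Sigma$ be a closed connected oriented surface and $D\subset\C$ a closed disc centred at $0$. Let $\omega$ be a symplectic form on $V:=\Sigma\times D$ with $\int_{\Sigma\times\{0\}}\omega=0$. There is a Lipschitz map $f:V\to D$, of class $W^{2,q}$ for all $q<2$, that equals the projection onto $D$ near $\partial V$ and satisfies $\pb(f)=0$ almost everywhere in a neighbourhood of $f^{-1}(0)$.
\end{proposition}

\subsection*{Local models}
A \emph{coframe} on a surface $S$ is a complex-valued $1$-form that maps each tangent plane isomorphically onto $\C$. If $S$ is oriented, it is \emph{positive} when these maps preserve orientation. Let $S$ be Lagrangian and let $f$ be a smooth submersion into $\C$, defined near $S$ and vanishing on $S$. We associate with $f$ the coframe
\begin{equation*}
 \alpha_f:=\bigl(\omega(\nu_1,\cdot)+i\,\omega(\nu_2,\cdot)\bigr)\big|_{TS},
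 \qquad\text{where } df(\nu_1)=1,\ df(\nu_2)=i.
\end{equation*}
This rule identifies trivializations of the normal bundle with coframes, and co-orientations with orientations. For $A:S\to GL_2(\R)$ one has
\begin{equation}\label{eq:change}
 \alpha_{f'}=A\,\alpha_f\quad\Longleftrightarrow\quad df'=(A^{T})^{-1}df\ \text{ along $S$.}
\end{equation}

On $\C^2$ consider the symplectic form $\omega_0:=d\lambda_0$, where $\lambda_0:=\frac12\im(\bar z\,dz-\bar w\,dw)$. The orientation given by $\omega_0^2$ is opposite to the complex one. Let
\begin{equation*}
 \varphi(z):=\frac{z^2}{\sqrt2\,|z|},\qquad\varphi(0):=0.
\end{equation*}
This map is Lipschitz and $|D^2\varphi|\aleq1/|z|$, so $\varphi\in W^{2,q}_{\mathrm{loc}}$ for $q<2$. In polar coordinates,
\begin{equation}\label{eq:phi}
 d\varphi=\tfrac1{\sqrt2}e^{2i\theta}(dr+2ir\,d\theta),
 \qquad\im(\bar\varphi\,d\varphi)=\im(\bar z\,dz),
 \qquad\det D\varphi=1.
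\end{equation}
By a \emph{model} we mean one of the maps
\begin{equation*}
 f_{\mathrm{cone}}(z,w):=\varphi(z)-w,
 \qquad
 f_{\mathrm{node}}(z,w):=\varphi(z)-\varphi(w),
\end{equation*}
or its complex conjugate. The zero set of $f_{\mathrm{cone}}$ is the graph of $\varphi$. That of $f_{\mathrm{node}}$ is the union of the transverse Lagrangian planes $\{w=\pm z\}$. Near every point of its zero set other than the origin, a model is a smooth submersion.

\begin{lemma}\label{la:models}
Every model $f$ satisfies $\pb(f)=0$ almost everywhere, and $\lambda_0$ is exact on the smooth part of each level set of $f$. Each component of $f^{-1}(0)\setminus\{0\}$ has a coordinate $\zeta\in\C\setminus\{0\}$ in which
\begin{equation}\label{eq:end}
 \alpha_f=-i\,d\varphi(\zeta).
\end{equation}
One can take $\zeta=z$ for $f_{\mathrm{cone}}$ and $f_{\mathrm{node}}$, and $\zeta=i\bar z$ for their conjugates.
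\end{lemma}

\begin{proof}
The bracket is the Jacobian in $z$ minus the Jacobian in $w$, so it vanishes by \eqref{eq:phi}. Let $f$ be $f_{\mathrm{cone}}$ or $f_{\mathrm{node}}$. On $\{f=c\}$, the second identity in \eqref{eq:phi} gives $\lambda_0=\frac12\im(\bar c\,d\varphi(z))$, which is exact. We may take $\nu_1,\nu_2$ in the $z$-plane. Since $\varphi$ preserves area, this gives $\alpha_f=d\im\varphi(z)-i\,d\re\varphi(z)$, which is \eqref{eq:end}. For the conjugates, use $\alpha_{\bar f}=\overline{\alpha_f}$ and $\varphi(i\bar z)=-\overline{\varphi(z)}$.
\end{proof}

\subsection*{Singular Lagrangian surfaces}
A \emph{singular Lagrangian} in a symplectic four-manifold is a compact set $Z$ with a finite subset $Z_0$ such that
\begin{enumerate}
\item $S:=Z\setminus Z_0$ is a connected oriented embedded Lagrangian surface;
\item in a Darboux chart centred at any point of $Z_0$, the set $Z$ is the zero set of a model, and the coordinates $\zeta$ are positively oriented on $S$.
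\end{enumerate}
Conjugating the models shows that the orientation of $S$ may be reversed. Adding one point to each end of $S$ gives a closed surface $L$, and $Z$ is $L$ with some pairs of points identified. In particular $H_2(Z)=\Z[Z]$. All homology and cohomology groups have integer coefficients.

We use the relative Gromov--Lees theorem \cite{L76}, \cite[Section~3.4.2]{G86}, \cite[Chapter~16]{EM02} in the following form. Let $j$ be a smooth map from a compact connected oriented surface $L_1$ to a symplectic four-manifold $U$. Assume that $j$ is a Lagrangian immersion near $\partial L_1$, that $\int_{L_1}j^*\omega=0$, and that $dj$ extends from a neighbourhood of $\partial L_1$ to an injective bundle map $TL_1\to j^*TU$ with Lagrangian image. Then $j$ is homotopic to a Lagrangian immersion, relative to a neighbourhood of $\partial L_1$.

\begin{lemma}\label{la:surface}
Under the assumptions of \cref{pr:onefibre}, the interior of $V$ contains a singular Lagrangian $Z$ that is homologous to $\Sigma\times\{0\}$ and for which $L$ has genus at least two.
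\end{lemma}

\begin{proof}
Represent $[\Sigma\times\{0\}]$ by a map $j$ from a closed connected oriented surface $L_0$ of genus at least two into the interior of $V$. Let $m:=\langle c_1(j^*TV),[L_0]\rangle$.

The complex coordinates $(z,\bar w)$ are compatible with $\omega_0$. On the cone $\{w=\varphi(z)\}$, with $z=re^{i\theta}$, we have
\begin{equation*}
 dz\wedge d\bar w=-\tfrac{3i}{\sqrt2}\,e^{-i\theta}\,r\,dr\wedge d\theta.
\end{equation*}
So the complex determinant of the differential has winding number $-1$ around the vertex if the cone is parametrized by $z$, and $+1$ if it is parametrized by $\bar z$. After a homotopy, $j$ parametrizes such cones on $|m|$ disjoint discs of $L_0$, with images in disjoint Darboux balls and with winding numbers adding up to $m$, and $j$ is smooth away from the vertices. Let $L_1$ be the complement of smaller concentric discs.

The space of Lagrangian frames is homotopy equivalent to $U(2)$, whose fundamental group is detected by the determinant. Hence the only obstruction to extending $dj$ from $\partial L_1$ is the difference between $m$ and the sum of the winding numbers, which is zero. The cones are Lagrangian, so $\int_{L_1}j^*\omega=0$. By the Gromov--Lees theorem we may assume that $j$ is a Lagrangian immersion away from the vertices. After a generic perturbation through Lagrangian immersions, fixed near the vertices, each vertex has a single preimage and all multiple points are transverse double points.

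Any two germs of transverse pairs of Lagrangian surfaces are symplectomorphic. At a double point that is negative with respect to $\omega^2$, choose a Darboux chart in which the branches are $\{w=\pm z\}$. They then carry both the complex orientation or both the opposite one. So the double point is described by $f_{\mathrm{node}}$ or by its conjugate.

We remove the positive double points by Lagrangian surgery \cite{LS91,P91}. Choose coordinates $(u,v)\in\C^2$ in which $\omega=\re(du\wedge dv)$ and the branches are the axes. Now $\omega^2$ gives the complex orientation, so again the branches carry both the complex orientation or both the opposite one. For small $t>0$ the annulus $\{uv=t\}$ is Lagrangian. Along the two axes it is the graph of the exact forms $\pm t\,d\log|u|$ and $\pm t\,d\log|v|$. Cutting off these primitives glues the annulus to the branches, compatibly with their orientations. This increases the genus and preserves connectedness and the homology class.
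\end{proof}

\subsection*{Closed coframes}
Let $Z$ be a singular Lagrangian. We call a positive coframe on $S$ \emph{admissible} if it is closed and is given by \eqref{eq:end} near each puncture. Two admissible coframes are related by $\alpha'=A\alpha$, where $A:S\to GL_2^+(\R)$ is the identity outside a compact set. Since $GL_2^+(\R)$ deformation retracts onto the circle, $A$ has a class $[A]\in H^1_c(S)$.

The next lemma is what allows us to match the topology of the given map. The effect of a Dehn twist on a framing is classical, see \cite{HJ89}.

\begin{lemma}\label{la:coframes}
Assume that $L$ has genus $\ell\ge2$ and that $S$ has $2\ell-2$ punctures. Then admissible coframes exist. If $\alpha$ is admissible and $a\in H_c^1(S)$, there is an admissible coframe $A\alpha$ with $[A]=a$.
\end{lemma}

\begin{proof}
A double cover $\pi$ of the torus $\C/(\Z+i\Z)$ with $2\ell-2$ branch points has genus $\ell$. Near a branch point, $\pi=\mathrm{const}-i\varphi(\zeta)$ in a topological coordinate $\zeta$ that is smooth and positively oriented off that point. There is an orientation-preserving diffeomorphism from $S$ onto the complement of the branch points that matches the coordinates $\zeta$ near the punctures. The pull-back of $d\pi$ is admissible.

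For an oriented simple closed curve $\gamma\subset S$, let $\gamma^*\in H^1_c(S)$ be its Poincar\'e dual. The group $H_c^1(S)$ is generated by the duals of nonseparating curves and of small loops around punctures. Classes add under successive modifications. So it suffices to realize these generators, with both signs, starting from any admissible $\alpha$.

Let $\gamma$ be a small loop around a puncture. Pull $\alpha$ back by the half twist $\zeta\mapsto e^{\pm i\pi\chi(|\zeta|)}\zeta$, where $\chi=1$ near $0$ and $\chi$ has small support. As $\varphi$ is even, the result is admissible. On the support of $\chi$ it equals
\begin{equation*}
 -i\,e^{\pm2\pi i\chi}\bigl(d\varphi\pm2\pi i\,\varphi\,d\chi\bigr).
\end{equation*}
By \eqref{eq:phi}, $d\varphi+it\varphi\,d\chi$ is a coframe for every real $t$. Hence $A$ is homotopic to the rotation by $\pm2\pi\chi$, and we obtain both classes $\pm\gamma^*$.

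For a general $\gamma$, let $W(\gamma)$ be the winding number of $\alpha(\dot\gamma)$. Take positively oriented coordinates $(t,r)\in\R/\Z\times[0,1]$ on an annulus along $\gamma$, and let $B(t,r)$ be the matrix of $\alpha$ in these coordinates. The loop $t\mapsto B(t,r)$ has degree $W(\gamma)$. Pull $\alpha$ back by the Dehn twist $(t,r)\mapsto(t\pm\chi(r),r)$, where $\chi$ increases from $0$ to $1$. The new matrix is $B(t\pm\chi(r),r)$ times a unipotent triangular matrix. So the two twists realize the classes $\pm W(\gamma)\gamma^*$.

If $\gamma$ is nonseparating, choose $\gamma'$ parallel to $\gamma$ in $L$, so that the annulus between them contains exactly one puncture. By \eqref{eq:phi}, the matrix of $\alpha$ in a trivialization of $TL$ over this annulus has degree one around the puncture. Hence $W(\gamma')-W(\gamma)=\pm1$. Twisting along $\gamma'$ and $\gamma$ in opposite directions realizes both classes
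\begin{equation*}
 \pm\bigl(W(\gamma')\gamma'^*-W(\gamma)\gamma^*\bigr).
\end{equation*}
These equal $\pm\gamma^*$ up to multiples of the dual of the loop around the puncture, which we have already realized.
\end{proof}

\begin{lemma}\label{la:foliation}
Let $\alpha$ be an admissible coframe. There is a map $f$ from a neighbourhood of $Z$ to $\C$, with $f^{-1}(0)=Z$ and $\pb(f)=0$ almost everywhere, that equals the model near each point of $Z_0$ and is a smooth submersion with $\alpha_f=\alpha$ near each point of $S$.
\end{lemma}

\begin{proof}
Fix a small $r$ such that \eqref{eq:end} describes $\alpha$ for $|\zeta|\le4r$ in each end. By Weinstein's theorem we identify a neighbourhood of $S$ with a neighbourhood of the zero section in $(T^*S,dp\wedge dq)$. For $c\in\C$ write $c\cdot\alpha:=\re(\bar c\,\alpha)$.

Over an annulus $\{r\le|\zeta|\le4r\}$ and for small $c$, the level set of the model with value $c$ is, near the zero section, the graph of a closed form $\beta_c$. This form depends smoothly on $c$, and $\beta_c=c\cdot\alpha+O(|c|^2)$. Near the annulus, $p\,dq-\lambda_0$ is closed and has zero period on the zero section, so it is exact. By \cref{la:models}, $\beta_c$ is therefore exact. So is $\alpha$ on the annulus, and we can write
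\begin{equation*}
 \beta_c=c\cdot\alpha+dg_c
\end{equation*}
with $g_c$ smooth in all variables and vanishing to second order at $c=0$.

Let $\chi$ be a cut-off function equal to $1$ on the sets $\{|\zeta|\le2r\}$ and supported in the sets $\{|\zeta|\le3r\}$. On the complement $S_r$ of the sets $\{|\zeta|\le r\}$ define the closed forms
\begin{equation*}
 \tilde\beta_c:=c\cdot\alpha+d(\chi g_c).
\end{equation*}
Since $\alpha$ is a coframe and $S_r$ has compact closure, $(x,c)\mapsto(x,\tilde\beta_c(x))$ is a diffeomorphism from $S_r\times\{|c|<\delta\}$ onto a neighbourhood of $S_r$ for small $\delta$. Define $f:=c$ there. This is a submersion with Lagrangian fibres and $\alpha_f=\alpha$. It equals the model over $\{r<|\zeta|<2r\}$. Together with the models it therefore defines the required map on a sufficiently small neighbourhood of $Z$.
\end{proof}

\begin{proof}[Proof of \cref{pr:onefibre}]
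Let $Z$ be given by \cref{la:surface}, and let $\mathrm{pr}:V\to D$ be the projection.

\emph{Step 1: a map that winds once around $Z$.} By duality,
\begin{equation*}
 H^2(V,\partial V)\cong H_2(V)
 \qquad\text{and}\qquad
 H^2(V,V\setminus Z)\cong H_2(Z).
\end{equation*}
The restriction of $\mathrm{pr}$ to $\partial V$ defines a class in $H^1(\partial V)$. Its coboundary in $H^2(V,\partial V)$ is dual to $\pm[\Sigma\times\{0\}]=\pm[Z]$. Hence this coboundary comes from $H^2(V,V\setminus Z)$, and it vanishes in $H^2(V\setminus Z,\partial V)$. This means that there is a smooth map
\begin{equation*}
 g:V\setminus Z\to D\setminus\{0\},\qquad g=\mathrm{pr}\ \text{ near $\partial V$.}
\end{equation*}
The coboundary of $[g]$ in $H_2(Z)=\Z[Z]$ is given by the degree of $g$ on a meridian of $S$, and it maps to a generator of $H_2(V)$. So this degree is $\pm1$. Reversing the orientation of $S$ if necessary, we assume that it is $1$.

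\emph{Step 2: counting the punctures.} Since $g$ has degree one on meridians, it determines up to homotopy a positive trivialization of the normal bundle of $S$, and thus a positive coframe $\alpha_0$. In a small ball around a point of $Z_0$, the complement of $Z$ is homotopy equivalent to a circle or a torus, and its first homology is generated by the meridians. So $g$ is homotopic there to the model, through maps into $\C\setminus\{0\}$. By \eqref{eq:phi} and \eqref{eq:end}, $\alpha_0$ is homotopic to $\zeta\,d\zeta$ around each puncture. The vector field $\alpha_0^{-1}(1)$ thus has index $-1$ at each puncture. By the Poincar\'e--Hopf theorem there are $2\ell-2$ punctures, where $\ell\ge2$ is the genus of $L$. Hence \cref{la:coframes} applies.

\emph{Step 3: choice of the coframe.} Take an admissible $\alpha$, and let $f_0$ be the map given by \cref{la:foliation}. For a small open neighbourhood $N$ that deformation retracts onto $Z$, duality gives the exact sequence
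\begin{equation*}
 0\to H^1(Z)\to H^1(N\setminus Z)\to H_2(Z).
\end{equation*}
The quotient $f_0/g$ has degree zero on meridians, so it defines a class $o(f_0)\in H^1(Z)$.

Suppose that $f_0'$ comes in the same way from an admissible coframe $A\alpha$. Extend $A$ continuously to $N$, by the identity near $Z_0$. Near $Z_0$ we have $f_0'=f_0$, and along the rest of $Z$ we have $f_0'=(A^T)^{-1}f_0+o(|f_0|)$ by \eqref{eq:change}. As $A\mapsto(A^T)^{-1}$ fixes the rotations, $o(f_0')-o(f_0)$ is the image of $[A]$ under
\begin{equation*}
 H_c^1(S)=H^1(Z,Z_0)\to H^1(Z).
\end{equation*}
This map is onto because $Z_0$ is finite. By \cref{la:coframes} we can therefore choose $\alpha$ so that $o(f_0)=0$.

\emph{Step 4: gluing.} We now have $f_0=ge^{u}$ on $N\setminus Z$ for a continuous complex-valued function $u$. Shrink $N$ so that $f_0(N)\subset D$. Take $\chi\in C_c^\infty(N,[0,1])$ equal to $1$ near $Z$, and set
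\begin{equation*}
 f:=g\,e^{\chi u}\ \text{ on $V\setminus Z$},\qquad f:=0\ \text{ on $Z$}.
\end{equation*}
Then $f^{-1}(0)=Z$, $f=f_0$ near $Z$, and $f=\mathrm{pr}$ near $\partial V$. The values of $f$ lie in $D$ because $|f|=|g|^{1-\chi}|f_0|^\chi$. Locally, $f$ is either smooth or a smooth function of the point and of $\varphi(z),\varphi(w)$ in one of the Darboux charts. So it is Lipschitz and belongs to $W^{2,q}$ for all $q<2$.
\end{proof}

\section{Approximation by commuting functions}\label{s:approx}

It remains to collapse the target onto a grid, away from the values that we have treated. For surfaces, such a collapse was used by Zapolsky \cite{Z10}.

\begin{proof}[Proof of \cref{th:closure}]
The map $F$ is proper over $\C\setminus\{0\}$. So if $y\ne0$ is a regular value and $D$ is a small closed disc centred at $y$, then $F^{-1}(D)$ has finitely many components. Each of them is of the form $V=\Sigma\times D$, with $F$ the projection.

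Assume (1). Let $\sigma$ be a $2$-form with integral one, compactly supported in the interior of $D$. For large $k$, the linear homotopy from $F$ to $F_k$ keeps the image of $\partial V$ away from $\supp\sigma$. Stokes' theorem, which is valid for Lipschitz maps, gives
\begin{equation*}
 \pm\int_\Sigma\omega=\int_VF^*\sigma\wedge\omega=\int_VF_k^*\sigma\wedge\omega.
\end{equation*}
The last integrand vanishes almost everywhere by \eqref{eq:bracket}. This proves (2).

Assume (2), and tile $\C$ by the closed squares with vertices in $\varepsilon(\Z+i\Z)$ and side $\varepsilon$. In the interior of each square $Q$ choose, by Sard's theorem, a regular value $y_Q$ and a disc $D_Q$ as above. On each of the finitely many components of the sets $F^{-1}(D_Q)$, replace $F$ by $y_Q+f$, with $f$ given by \cref{pr:onefibre}. The resulting map $\tilde F$ is Lipschitz and lies in $W^{2,q}$ for $q<2$. At every point, $F$ and $\tilde F$ take values in a common square. By compactness there are smaller discs $D_Q'$ centred at $y_Q$ such that
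\begin{equation}\label{eq:good}
 \pb(\tilde F)=0\quad\text{almost everywhere on }\bigcup_Q\tilde F^{-1}(D_Q').
\end{equation}

Let $\kappa:\R\to\R$ be smooth, nondecreasing, and equal to $j\varepsilon$ near $j\varepsilon$ for each $j\in\Z$. The map $y_1+iy_2\mapsto\kappa(y_1)+i\kappa(y_2)$ preserves each square $Q$, and on $Q$ its Jacobian vanishes outside a compact subset $K_Q$ of the interior. Precompose it with a diffeomorphism, supported in the interiors of the squares, that maps each $D_Q'$ onto a set containing $K_Q$. We obtain a smooth map $\Phi$ that preserves each square and fixes $0$, and whose Jacobian vanishes outside the discs $D_Q'$.

By \eqref{eq:chain} and \eqref{eq:good}, $\pb(\Phi\circ\tilde F)=0$ almost everywhere. The map $\Phi\circ\tilde F$ has the required regularity, vanishes where $F$ does, and satisfies $|\Phi\circ\tilde F-F|\le\sqrt2\,\varepsilon$.
\end{proof}

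Rigidity fails in higher dimensions as well.

\begin{corollary}\label{co:alldim}
On every symplectic manifold of dimension $2n\ge4$ there are smooth functions $H,G$ with $\{H,G\}\not\equiv0$ that are uniform limits of Lipschitz functions $H_k,G_k$ with $\{H_k,G_k\}=0$ almost everywhere. All these functions are supported in one Darboux ball and belong to $W^{2,q}$ for every $q<2$.
\end{corollary}

\begin{proof}
Take $F\in C_c^\infty(\R^4,\C)$ with small support and $\pb(F)\not\equiv0$, and let $F_k$ be given by \cref{th:closure}. If $n>2$, multiply $F$ and $F_k$ by a nonzero real function $\chi\in C_c^\infty(\R^{2n-4})$ of the remaining variables, with small support. This multiplies the brackets by $\chi^2$.
\end{proof}

Finally we turn to displaceable fibres. We use the theorem of Laudenbach--Sikorav \cite{LS94} and Polterovich \cite{P95}: in a symplectic four-manifold, a closed connected surface with trivial normal bundle that is not Lagrangian can be displaced by a Hamiltonian diffeomorphism.

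\begin{corollary}\label{co:displace}
Lipschitz pairs that commute almost everywhere are uniformly dense in $C(\CP^2,\R^2)$. There is such a pair all of whose joint level sets are displaceable by Hamiltonian diffeomorphisms.
\end{corollary}

\begin{proof}
A component of a regular fibre has self-intersection zero, so in $\CP^2$ it is null-homologous. The first assertion thus follows from \cref{th:closure}.

A displaceable compact set has a displaceable neighbourhood. By compactness, the maps whose fibres are all displaceable form an open subset of $C(\CP^2,\R^2)$, and it suffices to find one of them. Let $\mu$ be the standard moment map, normalized so that $\mu^{-1}(0)$ is the Clifford torus. Every other fibre is displaced by a permutation of the homogeneous coordinates. In action--angle coordinates $(p,q)$ near the Clifford torus, where $\mu=p$, set
\begin{equation*}
 F:=p+\delta\,\chi(p)\,(\sin2\pi q_2,0).
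\end{equation*}
Here $\chi$ takes values in $[0,1]$, has small support, and equals $1$ on $\{|p|\le2\varrho\}$. Extend $F$ by $\mu$. If $\delta>0$ is small, the fibres over $\{|y|\ge\varrho\}$ remain displaceable, again by compactness. The fibres over $\{|y|\le\varrho\}$ are graphs of $1$-forms that are not closed. They are therefore non-Lagrangian tori with trivial normal bundle, and they are displaceable too.
\end{proof}

\end{document}
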